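\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[The contact property below the second critical value]{On the Contact Property of the Restricted Three-Body Problem below the Second Critical Value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kim and Ruck recently showed that, for equal masses, the regularized bounded component of the planar circular restricted three-body problem is of contact type at all energies between the first two critical values. We give a short proof of their theorem, with no numerical or polynomial estimates. The linear Liouville vector field $p_1\partial_{p_1}+q_2\partial_{q_2}$ shows that the action grows linearly along every orbit, and averaging the canonical one-form along the flow then produces a contact form. The same proof applies to every mass ratio and every regular energy below the second critical value.
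\end{abstract}

\maketitle

\centerline{\small \textbf{Keywords:} Three-Body Problem $\cdot$ Contact Type $\cdot$ Liouville Vector Field}
\smallskip
\centerline{\small \textbf{Mathematics Subject Classification:} 70F07 $\cdot$ 53D10 $\cdot$ 37J55}

\tableofcontents

\section{Introduction}

In the planar circular restricted three-body problem (PCR3BP), two primaries revolve on circles and attract a particle of negligible mass that moves in their plane. Many tools of symplectic topology apply to an energy level of this system once it is known to be of contact type. Albers, Frauenfelder, van Koert and Paternain \cite{AFvKP12} established this property for the regularized bounded components below and slightly above the first critical value. The whole interval between the first two critical values was recently reached in two cases: by Liu and Salom\~ao \cite{LS26} for sufficiently small mass ratios, and by Kim and Ruck \cite{KR26} for equal masses.

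The aim of this paper is a simpler proof of the theorem of Kim and Ruck. Equality of the masses plays no role in it, so we fix any $\mu\in(0,1)$. The primaries have masses $m_1=1-\mu$ and $m_2=\mu$ and sit at the points $e_1=-\mu$ and $e_2=1-\mu$ of $\R^2=\C$. With $r_j=|q-e_j|$, the Hamiltonian is
\[
H(q,p)=\frac12\left[(p_1-q_2)^2+(p_2+q_1)^2\right]+U(q),\qquad
U(q)=-\frac{m_1}{r_1}-\frac{m_2}{r_2}-\frac12|q|^2 .
\]
We use the classical description of its critical points, see \cite[Section 4]{AFvKP12} or \cite{FvK18}. There are exactly five, and they can be labeled so that
\[
H(L_1)<H(L_2)\le H(L_3)<H(L_4)=H(L_5).
\]
The positions $\ell_2$ and $\ell_3$ of $L_2$ and $L_3$ are real, both primaries lie strictly between them, and $H(L_k)=U(\ell_k)$ for $k=2,3$.

We regularize collisions by elliptic coordinates, as in \cite{LS25,KR26}. This replaces $H^{-1}(c)$ by the zero level of a smooth Hamiltonian $K_c$ on $M=T^*(\R\times\R/2\pi\Z)$, which is invariant under an involution $\sigma$; see Section \ref{sec:elliptic}. Let $\Sigma_c$ be the union of those connected components of $K_c^{-1}(0)$ that contain collisions. For $H(L_1)<c<H(L_2)$ this is the regularized bounded component. For $c<H(L_1)$ it has one component around each primary.

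\begin{theorem}\label{thm:main}
Let $0<\mu<1$, and let $c<H(L_2)$ with $c\ne H(L_1)$. There is a smooth $\sigma$-invariant Liouville vector field $Y$ on $M$ that is positively transverse to $\Sigma_c$, that is, $Y(K_c)>0$ on $\Sigma_c$. In particular, $\Sigma_c$ and $\Sigma_c/\sigma$ are of contact type.
\end{theorem}

The case $\mu=\frac12$, $H(L_1)<c<H(L_2)$ is \cite[Theorem 1.1]{KR26}.

The proof rests on one identity in the original coordinates. The Liouville vector field
\[
Z=p_1\partial_{p_1}+q_2\partial_{q_2}
\]
satisfies $Z(p_1-q_2)=p_1-q_2$ and $Z(p_2+q_1)=0$. Moreover,
\begin{equation}\label{eq:S}
\partial_{q_2}U=q_2\,(S-1),\qquad S:=\frac{m_1}{r_1^3}+\frac{m_2}{r_2^3}.
\end{equation}
Therefore
\begin{equation}\label{eq:key}
Z(H)=(p_1-q_2)^2+(S-1)\,q_2^2 .
\end{equation}
A concavity argument gives $S>1$ on the bounded Hill's region, so \eqref{eq:key} is a sum of two squares there. The field $Z$ is not yet the one we want, since $Z(H)$ has zeros and $Z$ does not extend smoothly over the collisions. However, an orbit spends no interval of time at either of these places, and a single time average removes both defects.

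\begin{remark}
Kim and Ruck separate the variables of the regularized potential, which uses $\mu=\frac12$, and locate its critical points. They then reduce the weak transversality of a nonlinear vector field to the sign analysis of an energy-dependent quintic polynomial, and interpolate with a second field to make it strict. None of these steps is needed here, and neither are the local constructions at the neck in \cite{AFvKP12,LS26}. On the other hand, the field of \cite{KR26} is given in closed form. This is used in their further results on collision orbits and on energies above $H(L_2)$, which we do not treat.
\end{remark}

\begin{remark}
Two ingredients of the proof are known. First, Nicholls \cite{Nic18} proved that for $c<H(L_2)$ the derivative $\partial_{q_2}U$ vanishes in the bounded Hill's region only on the $q_1$-axis. This is essentially the inequality $S>1$. He obtained it by a continuation argument going back to Birkhoff \cite{Bir15} and used it to find syzygies. We give a direct proof in Lemma \ref{lem:hill} by enclosing the Hill's region in a circle; a different circle serves as a barrier in \cite[Section 5]{AFvKP12}. Second, the passage from positive mean action to a contact form is the idea of the criterion of Sullivan \cite{Sul76} and McDuff \cite{McD87}, see also \cite{CMP04}. We carry it out by the standard averaging argument. Identity \eqref{eq:key} is a variant of the classical virial identity, with $q_2p_2$ in place of $q\cdot p$. We have not found it applied to the contact problem, nor have we found Theorem \ref{thm:main} for general $\mu$ in the literature.
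\end{remark}

The application to periodic orbits given by Kim and Ruck now holds for all masses, with their proof.

\begin{corollary}
If $0<\mu<1$ and $H(L_1)<c<H(L_2)$, then the flow on $\Sigma_c/\sigma$ has infinitely many simple periodic orbits.
\end{corollary}

\begin{proof}
By \cite{CGHHL}, a Reeb flow on a closed connected three-manifold other than $S^3$ or a lens space has infinitely many simple periodic orbits, provided that the contact structure has torsion first Chern class. This applies to $\Sigma_c/\sigma\cong\R P^3\#\R P^3$ (see \cite{AFvKP12,LS25}), whose second integral cohomology group is finite.
\end{proof}

\section{The planar circular restricted three-body problem}

From now on $c<H(L_2)$ and $c\neq H(L_1)$. In particular, $c$ is a regular value of $H$.

\subsection{Elliptic coordinates}\label{sec:elliptic}

Write points of $M$ as $(x,y)$, with $x=x_1+ix_2\in\C/2\pi i\Z$ and $y=y_1+iy_2\in\C$. Put $\lambda_0=y_1dx_1+y_2dx_2$ and $\omega=d\lambda_0$. Hamiltonian vector fields are defined by $\iota_{X_G}\omega=-dG$. A vector field $Y$ is Liouville if $d\iota_Y\omega=\omega$. For every vector field $Y$ and every function $G$ we have
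\begin{equation}\label{eq:dual}
Y(G)=(\iota_Y\omega)(X_G).
\end{equation}

Elliptic coordinates are defined by
\[
q=\frac12-\mu+\frac12\cosh x,\qquad p=\frac{2y}{\overline{\sinh x}} .
\]
The collision set $\mathcal C=\{\sinh x=0\}$ consists of the two cotangent fibers over the primaries. On $M\setminus\mathcal C$, the map $(x,y)\mapsto(q,p)$ is a double covering of the original phase space, with deck transformation $\sigma(x,y)=(-x,-y)$. It pulls $p_1dq_1+p_2dq_2$ back to $\lambda_0$. We use it to regard $H$ and $Z$ as defined on $M\setminus\mathcal C$. The functions
\[
r_1=\tfrac12(\cosh x_1+\cos x_2),\qquad r_2=\tfrac12(\cosh x_1-\cos x_2)
\]
are smooth on $M$, and $r_1r_2=\frac14|\sinh x|^2$. Hence
\begin{equation}\label{eq:K}
\begin{aligned}
K_c&:=r_1r_2\,(H-c)\\
&\phantom{:}=\tfrac12\left|y+\tfrac i2\,q\,\overline{\sinh x}\right|^2-m_1r_2-m_2r_1-r_1r_2\left(\tfrac12|q|^2+c\right)
\end{aligned}
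\end{equation}
extends to a smooth $\sigma$-invariant function on $M$. We need three facts.

\begin{itemize}
\item[(a)] On $K_c^{-1}(0)\setminus\mathcal C$ we have $H=c$, so $U(q)\le c$ and $dK_c=r_1r_2\,dH\neq0$.

\item[(b)] On the fiber over $e_j$ we have $K_c=\frac12|y|^2-m_j$. An orbit in $K_c^{-1}(0)$ therefore has $\dot x=y\ne0$ at a collision, and its collision times form a closed discrete set. Together with (a), this also shows that $0$ is a regular value of $K_c$.

\item[(c)] The function $F:=q_2p_2$, extended by zero on $\mathcal C$, is continuous on $M$. Indeed, $|q_2|\le\min(r_1,r_2)$ and $|p|=|y|/\sqrt{r_1r_2}$, so that
\[
|F|\le|y|\min\left(\sqrt{r_1/r_2},\sqrt{r_2/r_1}\right).
\]
\end{itemize}

\subsection{Hill's regions}

Let $D\subset\C$ be the open disk whose diameter is the segment from $\ell_2$ to $\ell_3$. It contains both primaries.

\begin{lemma}\label{lem:hill}
We have $U>c$ on $\partial D$. If $q\in D\setminus\{e_1,e_2\}$ and $U(q)\le c$, then $S(q)>1$.
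\end{lemma}

\begin{proof}
The circle $\partial D$ has the equation $|q|^2=(\ell_2+\ell_3)q_1-\ell_2\ell_3$. Along it, $|q|^2$ and $r_j^2=|q|^2-2e_jq_1+e_j^2>0$ are thus affine functions of $q_1$. Since $t\mapsto-t^{-1/2}$ is concave, $U|_{\partial D}$ is a concave function of $q_1$, and it takes its minimum at $\ell_2$ or $\ell_3$. This gives $U\ge H(L_2)>c$ on $\partial D$.

For the second assertion we may assume $q_2\ge0$, because $U$ and $S$ are even in $q_2$. Move vertically upward from $q$ to $\partial D$. The value of $U$ is at most $c$ at the start and greater than $c$ at the end, so $\partial_{q_2}U>0$ at some intermediate point $q'$. By \eqref{eq:S} we have $S(q')>1$. Both $r_1$ and $r_2$ increase along the way, and hence $S(q)\ge S(q')>1$.
\end{proof}

By (a) and the lemma, no point of $K_c^{-1}(0)$ lies over $\partial D$. Each component of $\Sigma_c$ contains a point over a primary, so $\Sigma_c$ lies over $D$. Consequently,
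\begin{equation}\label{eq:Sbig}
S>1\quad\text{on }\Sigma_c\setminus\mathcal C .
\end{equation}
Moreover, $\cosh x_1=r_1+r_2$ is bounded on $\Sigma_c$, and then so is $y$, by \eqref{eq:K}. Thus $\Sigma_c$ is a compact hypersurface.

\section{Below the second critical value: proof of Theorem \ref{thm:main}}

Multiply $K_c$ by a $\sigma$-invariant compactly supported smooth function that equals $1$ near $\Sigma_c$. Let $X$ be the Hamiltonian vector field of the product and $\phi^t$ its flow. This flow is complete, preserves $\omega$ and $\Sigma_c$, and commutes with $\sigma$. Near $\Sigma_c$ we have $X=X_{K_c}$. For $z\in\Sigma_c$ consider the action
\[
A(z,t):=\int_0^t\lambda_0(X)(\phi^sz)\,ds .
\]

\medskip
\noindent{\bf Step 1.} For each $z\in\Sigma_c$, the function $h(t):=A(z,t)-F(\phi^tz)$ is strictly increasing.

\medskip
Away from $\mathcal C$ we have $\iota_Z\omega=p_1dq_1-q_2dp_2=\lambda_0-dF$. If $t$ is not a collision time, then \eqref{eq:dual}, (a), \eqref{eq:key} and \eqref{eq:Sbig} give, at the point $\phi^tz$,
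\[
h'(t)=(\lambda_0-dF)(X)=Z(K_c)=r_1r_2\left[(p_1-q_2)^2+(S-1)\,q_2^2\right]\ge0 .
\]
The collision times are discrete by (b), and $h$ is continuous by (c). Hence $h$ is nondecreasing.

If $h$ were not strictly increasing, it would be constant on an open interval without collisions. There $q_2=0$ and $\dot q_1=r_1r_2(p_1-q_2)=0$, so $q$ is constant. Since $\dot q=r_1r_2(p+iq)$, the momentum $p=-iq$ is constant as well. The orbit is then an equilibrium, which contradicts (a).

\medskip
\noindent{\bf Step 2.} There is an integer $N\geq1$ such that $A(z,N)>0$ for all $z\in\Sigma_c$.

\medskip
The function $z\mapsto A(z,1)-F(\phi^1z)+F(z)$ is continuous on the compact set $\Sigma_c$, and it is positive by Step 1. Let $\delta>0$ be its minimum. Adding its values at $z,\phi^1z,\dots,\phi^{N-1}z$, we obtain
\[
A(z,N)\ge N\delta-2\max_{\Sigma_c}|F| ,
\]
which is positive for large $N$.

\medskip
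\noindent{\bf Step 3.} We construct the Liouville vector field.

\medskip
Define a one-form $\lambda$ and a vector field $Y$ on $M$ by
\[
\lambda:=\frac1N\int_0^N(\phi^s)^*\lambda_0\,ds,\qquad \iota_Y\omega=\lambda .
\]
Both are smooth and $\sigma$-invariant, since $\lambda_0$ is and $\phi^s$ commutes with $\sigma$. The flow preserves $\omega$, so $d\lambda=\omega$ and $Y$ is Liouville. The flow also preserves $X$, so \eqref{eq:dual} and Step 2 give
\[
Y(K_c)(z)=\lambda(X)(z)=\frac{A(z,N)}{N}>0\qquad\text{for all }z\in\Sigma_c .
\]
Thus $Y$ is positively transverse to $\Sigma_c$, and $\lambda$ restricts to a contact form on it. The two fixed points of $\sigma$ lie in $\mathcal C\cap\{y=0\}$, which is disjoint from $\Sigma_c$ by (b). Hence $Y$ and $\lambda$ descend to the quotient near $\Sigma_c/\sigma$, which is therefore of contact type as well. \qed

\end{document}
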